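\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\pp{\mathbb{P}}
\def\vv{\mathbb{V}}
\def\uu{\mathbb{U}}
\def\qbar{\overline{\mathbb{Q}}}
\def\hh{\mathcal{H}}
\def\xx{\mathcal{X}}
\def\cl{\mathfrak{z}}
\def\tr{\operatorname{tr}}
\def\hfal{h_{\mathrm{Fal}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Non-negativity of the Gross--Schoen height]{Non-negativity of the Gross--Schoen height outside a set of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using an inequality between the Arakelov--Green function and the Bergman kernel, we prove that in each genus the Gross--Schoen cycle has non-negative height for every curve over $\qbar$ of sufficiently large Faltings height. Thus Zhang's conjectural sharp lower bound for the self-intersection of the dualising sheaf has at most finitely many exceptions of given genus and degree.
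\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

The purpose of this paper is to prove the arithmetic Hodge index inequality for the Gross--Schoen cycle of every curve over $\qbar$ whose Faltings height exceeds a constant depending only on the genus (cf.\ Theorem \ref{main} below). In particular, the inequality has at most finitely many exceptions of given genus over number fields of bounded degree (cf.\ Corollary \ref{finite}).

We recall the problem. Let $X$ be a curve of genus $g\geq 2$ over a number field and let $\xi=K_X/(2g-2)$. Gross and Schoen \cite{gs} define a homologically trivial modified diagonal $\Delta_\xi$ on $X^3$, together with its Beilinson--Bloch height $h(X)$. By Zhang \cite[Theorem 1.3.1]{zh},
\begin{equation}\label{zhang}
h(X)=\frac{2g+1}{2g-2}\,\omega_a^2-\sum_v n_v\,\varphi_v(X)\, .
\end{equation}
Here $\omega_a^2$ is the admissible self-intersection of the dualising sheaf, the $\varphi_v$ are local invariants and the $n_v$ are the usual weights. On a hyperelliptic curve, $\langle\omega,\omega\rangle$ is a power of the pairing of two Weierstrass sections \cite[Proposition 6.1]{dj}, so that $\omega_a^2$ is a sum of local terms; in that case $h(X)=0$. In general the conjectures of Beilinson, Bloch and Gillet--Soul\'e predict that $h(X)\geq 0$ \cite[Conjecture 1.4.1]{zh}, that is,
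\begin{equation}\label{conj}
\omega_a^2\ \geq\ \frac{2g-2}{2g+1}\sum_v n_v\,\varphi_v(X)\, .
\end{equation}
De Jong \cite{dj2} proved this with the constant $2/(3g-1)$ in place of $(2g-2)/(2g+1)$, and Wilms \cite{wi} with $(g-1)/(2g+1)$.

The closest earlier result is due to Gao and Zhang \cite{gz}. They prove $h\geq\epsilon\hfal-c$ on a dense open subset of the moduli space. Its complement, the \emph{Betti stratum}, is the union of the analytic arcs along which the Abel--Jacobi class of $\Delta_\xi$ is locally constant. No such lower bound holds there, and the stratum has not been determined. Besides the hyperelliptic locus it contains the families studied in \cite{ls}, \cite{qz} and \cite{two}. We show that $h\geq0$ at \emph{every} algebraic point of the Betti stratum.

The main idea is to move along such an arc to the boundary of the moduli space and to read off the height there. This rests on two results about degenerations. The first says that if the Abel--Jacobi class is locally constant in a degenerating family, then every component of the stable limit is hyperelliptic or of genus at most one (Theorem \ref{boundary}). We deduce it from an inequality for the Arakelov--Green function (Proposition \ref{ineq}). The second says that at any stable limit the constant terms of the local heights add up to
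\[ \sum_u h(C_u)+6\sum_u q_u\, , \]
where the $C_u$ are the components and each $q_u$ is an explicit non-negative N\'eron--Tate expression in the nodes (Theorem \ref{limit}). The arcs need not be algebraic. We deal with this by the Ax--Schanuel theorem and a comparison of $h$ with a N\'eron--Tate height (Proposition \ref{compare}).

The leading terms of our asymptotic expansions go back to de Jong \cite{dj3} and de Jong--Shokrieh \cite{djs}. Finer expansions of Green functions are in \cite{an}. Constant terms have been related to heights on the special fibre in other situations in \cite{bjs} and \cite{gsp}. For other ways of detecting these cycles on a degenerate fibre, see \cite{cel} and \cite{ss}.

\section{A local formula for the height}\label{local}

In this section we write $h(X)$ as a sum of local Dirichlet energies. Throughout, $K\subset\cc$ is a number field, enlarged when necessary. For a place $v$ we put $n_v=[K_v:\qq_v]/[K:\qq]$, and all heights and intersection numbers are divided by $[K:\qq]$. The N\'eron--Tate pairing $\langle\,,\rangle$ on a Jacobian is minus the arithmetic intersection pairing, and $|D|^2=\langle D,D\rangle$.

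Let $X$ have genus $g\geq1$. At each place we define a $g\times g$ matrix $m$ of measures, of total mass the identity. If $v$ is archimedean, we write $\alpha\overline\beta$ for $\frac i2\alpha\wedge\overline\beta$ and put $m_{ij}=\omega_i\overline\omega_j$, for an orthonormal basis $(\omega_i)$ of the holomorphic differentials. If $v$ is finite, we work on the reduction graph $\Gamma$, metrised so that an annulus $|t|_v<|z|_v<1$ has length $-\log|t|_v$. Its vertices $u$ have genera $g_u$, and its canonical divisor is $K_\Gamma=\sum_u(2g_u-2+\operatorname{val}u)\delta_u$. A \emph{cycle} is a real flow without sources. Choose a basis $(a_i)$ of the cycles, orthonormal for $\int a^2dx$. Then $m$ is block diagonal, with one block $(a_ia_j\,dx)$ and a block $\delta_u\cdot\mathrm{Id}_{g_u}$ for each vertex $u$. We represent points of $X$ as the ends of infinite legs attached to $\Gamma$.

In both cases $\mu=\frac1g\tr m$ is the canonical measure \cite{fa}, \cite{zh93}. Let $\Delta$ be $-\frac1{2\pi}d{*}d$ on a surface and $-d^2/dx^2$ on a graph. The Green kernel $G=G_v$ is defined by $\Delta G(x,\cdot)=\delta_x-\mu$ and $\int G(x,\cdot)\mu=0$. On a surface it is minus the logarithm of the function called $G$ in \cite{dj}. Given a local coordinate $z$ at a point $x$, we put $G(x,x)=\lim_{y\to x}(G(x,y)+\log|z(y)|_v)$. This depends only on the cotangent vector $dz$.

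We identify points with their Dirac measures and write $G(\sigma,\tau)=\iint G\,\sigma\,\overline\tau$. For measures of mass zero we write $E(\sigma,\tau)$ instead, and $E(\sigma)=E(\sigma,\sigma)$. This is the Dirichlet pairing of the two potentials, regularised at common point masses. It does not depend on $\mu$, and so it also makes sense in genus zero.

The sum $(x,y)=\sum_vn_vG_v(x,y)$ is the admissible pairing of \cite{zh93}. The adjunction formula and the identity $(x-\xi,y-\xi)=-\langle x-\xi,y-\xi\rangle$, where $\xi=\omega_a/(2g-2)$, give
\begin{equation}\label{pairing}
(x,y)=-\langle x-\xi,y-\xi\rangle+\frac{|x-\xi|^2+|y-\xi|^2}{2g}-\varpi\, ,\qquad\varpi=\frac{\omega_a^2}{4g(g-1)}\, ,
\end{equation}
also when $x=y$. For $g=1$ we have $(x,y)=\frac12|x-y|^2$, so that \eqref{pairing} holds with $\varpi=0$ and any origin $\xi$.

Now let $g\geq2$. Choose a point $x$ with a cotangent vector and two $\qq$-divisors $\xi,\xi'$ in the class $K_X/(2g-2)$, with pairwise disjoint supports. Put
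\begin{equation}\label{Lambda}
\Lambda_v=(2g+1)\big[(g-1)E(x-\xi,x-\xi')-gE(x-\mu)\big]-\sum_{i,j}E(m_{ij}-\delta_{ij}\mu)\, .
\end{equation}

\begin{proposition}\label{localformula}
We have $h(X)=2\sum_vn_v\Lambda_v$. The same holds over the function field of a curve.
\end{proposition}

We need one lemma.

\begin{lemma}\label{phi}
At every place, $\varphi_v=2\sum_{i,j}G(m_{ij},m_{ij})=2\sum_{i,j}E(m_{ij}-\delta_{ij}\mu)$.
\end{lemma}

\begin{proof}
The second equality holds because $G(\mu,\cdot)=0$. At an archimedean place the first is the definition of $\varphi_v$. On a graph of total length $\ell$, with $r(x)=G(x,x)$, the definition is
\[ \varphi=-\frac\ell4+\frac14\int r\cdot\big((10g+2)\mu-K_\Gamma\big)\, . \]
For $x$ inside an edge put $f_x=\partial_xG(x,\cdot)$. This function is harmonic away from $x$ and has one-sided limits $(r'(x)\pm1)/2$ at $x$. Its derivative is the cycle $-\sum_ia_i(x)a_i$. Green's identity for $G(x,\cdot)$ and $f_x^2/2$, on the graph cut at $x$, gives
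\[ \int G(x,y)f_x'(y)^2\,dy=\frac12\int f_x^2\,\mu+r(x)\sum_ia_i(x)^2+\frac{r'(x)^2-1}8\, . \]
We integrate over $x$, using $\int f_x(y)^2dx=r(y)$, and add the contribution $\sum_ug_ur(u)$ of the vertex blocks. This yields
\[ \sum_{i,j}G(m_{ij},m_{ij})=\Big(g+\frac12\Big)\int r\mu+\frac18\int r'^2dx-\frac\ell8\, . \]
Finally, $r+G(K_\Gamma,\cdot)$ is constant \cite{zh93}, so $\int r'^2dx=\int r\cdot((2g-2)\mu-K_\Gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{localformula}]
By \eqref{pairing}, the bracket in \eqref{Lambda} sums over $v$ to $-(g-1)|x-\xi|^2-g(x,x)=g\varpi$. Since \eqref{zhang} reads $h(X)=2g(2g+1)\varpi-\sum_vn_v\varphi_v$, Lemma \ref{phi} concludes the proof.
\end{proof}

\section{An inequality for the Arakelov--Green function}

Let $X$ be a compact Riemann surface of genus $g\geq2$. Let $\hh(X)$ be the space of real measures of mass zero in the span of the $\omega_i\overline\omega_j$. For $\sigma\in\hh(X)$ let $U_\sigma=G(\cdot,\sigma)$ be its potential and $\|\sigma\|$ its total variation. For $p\in X$ let $k_p$ be a holomorphic differential of norm one which is orthogonal to those vanishing at $p$. This is the normalised Bergman kernel at $p$.

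\begin{proposition}\label{ineq}
Let $p,q\in X$ and $\sigma=|k_p|^2-|k_q|^2$. Then
\[ U_\sigma(p)-U_\sigma(q)\ \geq\ \frac{\|\sigma\|^2}{4(g-1)^2}\, . \]
\end{proposition}

\begin{proof}
We use the determinant that occurs in Faltings' formula for the theta function (cf.\ \cite{fa} and \cite[Section 5]{dj}). For $y=y_1+\dots+y_{g-1}$ let $D(x,y)$ be the determinant of $\omega_1,\dots,\omega_g$ at $x,y_1,\dots,y_{g-1}$. Let $\nu_p$ be the probability measure on $\mathrm{Sym}^{g-1}X$ proportional to $|D(p,y)|^2$.

Taking $\omega_1=k_p$, we see that $\nu_p$ is the pull-back of a multiple of the translation invariant form $|\omega_2\wedge\dots\wedge\omega_g|^2$ on $\mathrm{Pic}^{g-1}X$. This has two consequences. First, the $\nu_p$-average of the divisor $y$ is the measure $\sum_{i\geq2}|\omega_i|^2=g\mu-|k_p|^2$. Second, $\nu_p$ is invariant under the birational involution $y\mapsto y'$ given by $y+y'\sim K_X$.

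For general $y$ the differential $D(\cdot,y)$ has divisor $y+y'$. Put $f=G(p,\cdot)-G(q,\cdot)$, extended additively to divisors. As the Arakelov metric on $K_X$ is admissible,
\[ \log\frac{d\nu_p}{d\nu_q}(y)=-2f(y+y')+\mathrm{const}\, . \]
By the two consequences, $\int f(y+y')\,d\nu_p=2\int f\cdot(g\mu-|k_p|^2)$, and likewise for $q$. Hence
\[ \int\log\frac{d\nu_p}{d\nu_q}\,(d\nu_p-d\nu_q)=4\int f\sigma=4\big(U_\sigma(p)-U_\sigma(q)\big)\, . \]
The left hand side is the sum of two relative entropies, so by Pinsker's inequality it is at least $\|\nu_p-\nu_q\|^2$. The first consequence gives $\|\sigma\|\leq(g-1)\|\nu_p-\nu_q\|$.
\end{proof}

\begin{corollary}\label{separate}
Suppose that there are points $p\neq q$ with $U_\sigma(p)=U_\sigma(q)$ for all $\sigma\in\hh(X)$, or that there is a point $p$ with $dU_\sigma(p)=0$ for all $\sigma\in\hh(X)$. Then $X$ is hyperelliptic.
\end{corollary}

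\begin{proof}
The $\omega_i\overline\omega_j$ are linearly independent. So $q\mapsto|k_q|^2$ is the canonical map followed by a smooth embedding of $\pp^{g-1}$. In the first case Proposition \ref{ineq} gives $|k_p|^2=|k_q|^2$. In the second case $U_\sigma(p)-U_\sigma(q)=O(\|\sigma\|\,|z(q)|^2)$ in a coordinate $z$ at $p$, so the proposition gives $\big\||k_p|^2-|k_q|^2\big\|=O(|z(q)|^2)$. In neither case is the canonical map an embedding.
\end{proof}

\section{Energies on a degenerating curve}\label{degenerate}

Let $\xx\to T$ be a generically smooth stable curve over a smooth curve, and let $s$ be a local parameter at a point $t_0\in T$. Let $\Gamma$ now be the dual graph of the fibre at $t_0$, and let $C_u$ be the normalisation of the component $u$, of genus $g_u$. At the node $e$ choose \'etale coordinates with $zw=s^{\ell_e}$, and give the edge $e$ length $\ell_e$. The half-edges at $u$ correspond to points $p\in C_u$, each with a coordinate $z$. We call $\rho=-\log|z|$ the coordinate on the \emph{end} $p$ of $C_u$.

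Fix a place and put $L=-\log|s|$. Cutting the fibre $X_s$ at the middle $\rho=\ell_eL/2$ of each neck divides it into \emph{pieces}, one for each $u$. At a finite place, for $L$ large, the piece $u$ of the graph of $X_s$ is exactly the graph of $C_u$ with truncated legs.

At an archimedean place we identify the piece $u$ differentiably with a part of $C_u$. We do this compatibly with the coordinates on the ends, and with coordinates along finitely many disjoint marked sections which avoid the nodes. The complex structures then differ by $O(|s|)$. We use a conformal metric which is $d\rho^2+d\theta^2$ on the necks and converges elsewhere. A quantity is \emph{negligible} if it is $O(e^{-cL})$ for some $c>0$, together with each of its derivatives.

The surfaces $X_s$ have bounded geometry and area $O(L)$, and their first eigenvalue is at least $c/L^2$. Hence a negligible measure of mass zero has a negligible potential. It follows that a $1$-form with negligible $d$ and $d*$ differs negligibly from its harmonic projection. We use this without further mention.

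Let $a$ be a cycle on $\Gamma$, with outflow $a_p$ along the half-edge $p$, and put $\partial_ua=\sum_{p\in C_u}a_p\,p$. The potential of $\partial_ua$ on $C_u$ is $a_p\rho+\mathrm{const}+O(e^{-\rho})$ on the end $p$. So the derivatives of these potentials match in the necks. They define a holomorphic differential $\eta_a$ on $X_s$ up to a negligible error, or a cycle $\eta_a$ at a finite place. We normalise it so that $\eta_a\overline\eta_b$ has mass $a_eb_e$ per unit length deep inside the neck $e$. By Stokes' theorem, $\eta_a$ is orthogonal to the holomorphic differentials (or cycles) of the $C_u$, and
\begin{equation}\label{gram}
\int\eta_a\overline\eta_b=L\int_\Gamma ab\,dx+\sum_uN_u(a,b)\, ,\qquad N_u(a,b)=E_u(\partial_ua,\partial_ub)\, ,
\end{equation}
both up to negligible errors. Here $E_u$ is the energy on $C_u$.

We call a family $\sigma$ of measures of mass zero on the $X_s$ \emph{tame} if, up to a negligible error, it is given on each piece $u$ by
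\[ \sigma_u+L^{-1}\sum_{i,j}c_{ij}(s)\,\eta_{a_i}\overline\eta_{a_j}\, . \]
Here the $c_{ij}(s)$ are required to converge as $s\to0$. The measure $\sigma_u$ on $C_u$ is independent of $s$, and consists of point masses at marked points and a smooth measure which is $O(e^{-\rho})$ on the ends. At a finite place the latter is replaced by a measure on a compact subgraph.

The \emph{shadow} $\sigma^\Gamma$ is the measure on $\Gamma$ with density $\sum c_{ij}a_ia_j$ on the edges and mass $\sigma_u(C_u)+L^{-1}\sum c_{ij}N_u(a_i,a_j)$ at $u$. After a negligible correction it has mass zero. Let $I_p(s)$ be the current leaving $u$ along $p$ for the source $\sigma^\Gamma$, and put
\[ D_u(\sigma)=\sigma_u-\sum_{p\in C_u}\lim_{s\to0}I_p(s)\cdot p\, . \]
This is a measure of mass zero on $C_u$.

\begin{lemma}\label{energy}
For tame $\sigma,\tau$ we have, as $s\to0$,
\[ E(\sigma,\tau)=L\,E_\Gamma(\sigma^\Gamma,\tau^\Gamma)+\sum_uE_u(D_u(\sigma),D_u(\tau))+o(1)\, . \]
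\end{lemma}

\begin{proof}
Let $d_e$ be the density of $\sigma^\Gamma$ on $e$. On the punctured curve $C_u$ we solve Poisson's equation for the given measure, with
\[ U_u=b_p-I_p(s)\rho-d_e\rho^2/(2L)+O(e^{-\rho/2}) \]
on the end $p$. This is possible because the currents balance the mass of $\sigma^\Gamma$ at $u$. The functions $U_u$ lie in a fixed finite-dimensional space and can be normalised to converge to the potential of $D_u(\sigma)$. In particular the $b_p$ are bounded.

The forms $dU_u$ match in the middle of the necks up to negligible errors. They glue to a closed form $J_\sigma$ with divergence $\sigma$, again up to a negligible error. The polynomial terms come from the potential of $\sigma^\Gamma$ on $\Gamma$, so they contribute no periods. Thus the class of $J_\sigma$ is represented by the forms $\pm(b_p-b_{p'})\,d\rho/(\ell_eL)$ on the necks $e=\{p,p'\}$. Its harmonic representative $\vartheta_\sigma$ therefore satisfies $\|\vartheta_\sigma\|_2^2=O(1/L)$.

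The potential of $\sigma$ has differential $J_\sigma-\vartheta_\sigma$, which is orthogonal to harmonic forms. So $E(\sigma,\tau)$ is the Dirichlet pairing of $J_\sigma$ and $J_\tau$, up to $O(1/L)$. In this pairing the polynomial terms, integrated over $0\leq\rho\leq\ell_eL/2$, give $LE_\Gamma(\sigma^\Gamma,\tau^\Gamma)$. The remaining integrand decays exponentially on the ends. By dominated convergence its integral over the piece $u$ tends to the regularised Dirichlet pairing $E_u(D_u(\sigma),D_u(\tau))$. At a finite place the argument is the same, without negligible errors.
\end{proof}

\section{Families with constant harmonic volume}

The Abel--Jacobi class of $\Delta_\xi$ is a section of the local system of real tori $H^3(X^3,\rr/\zz)$, called the normal function. The purpose of this section is to prove the following theorem. We work over $\cc$, with the notation of Section \ref{degenerate}.

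\begin{theorem}\label{boundary}
Suppose that the fibre at $t_0$ is singular and that the normal function is locally constant on a punctured neighbourhood of $t_0$. Then every $C_u$ of genus at least two is hyperelliptic.
\end{theorem}

We use Harris's harmonic volume. Let $\gamma$ be a loop on $X_s$. Let $\phi_j,\psi_j$ be finitely many real harmonic $1$-forms with period zero on $\gamma$ and with $\int\sum\phi_j\wedge\psi_j=0$. Solve $d{*}dU=-\sum\phi_j\wedge\psi_j$, and put
\[ I(\gamma)=\int_\gamma\Big({*}dU+\sum_jA_j\psi_j\Big)\, , \]
where $A_j$ is a primitive of $\phi_j$ along $\gamma$. For integral classes, $I(\gamma)$ modulo $\zz$ is a value of the harmonic volume. A fixed multiple of it is a coordinate of the normal function; see \cite{ha}, \cite{pu} for the Ceresa cycle and \cite[Section 3]{gz} for the comparison with $\Delta_\xi$. Now $I(\gamma)$ is continuous in $s$ and linear in $\sum\phi_j\otimes\psi_j$. So under the hypothesis of the theorem, $I(\gamma)$ \emph{is constant along the ray $s>0$}, provided that $\gamma$ and the real classes of the $\phi_j,\psi_j$ are kept constant.

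To treat the separating nodes we need a lemma. In it we rescale the coordinates so that each neck is given by $zw=t$ with $|z|,|w|\leq1$.

\begin{lemma}\label{bridge}
Let $e$ be a bridge of $\Gamma$, and let $\Omega\subset X_s$ consist of the neck $e$ and everything on its $w$-side. Suppose that along a sequence $s\to0$ we have smooth functions $\Psi$ and complex harmonic functions $A_j,B_j$ on $\Omega$ such that:
\begin{itemize}
\item[(i)] the $A_j,B_j$ have bounded Dirichlet integrals and mean zero on $|z|=1$;
\item[(ii)] $\overline\partial\Psi=\sum_jA_j\overline\partial B_j$;
\item[(iii)] $\Psi$ converges smoothly on compact subsets of $0<|z|<1$ to a function of the form $\mathrm{const}+cz+O(|z|^2)$.
\end{itemize}
Then $c=0$.
\end{lemma}

\begin{proof}
We use induction on the number of components on the $w$-side. Assume that $c\neq0$.

Let $\mathcal E(\rho)$ be the Dirichlet integral of $A_j$ beyond the circle $|z|=e^{-\rho}$. Stokes' theorem and Wirtinger's inequality give $\mathcal E\leq-\mathcal E'/2$, so $\mathcal E(\rho)=O(e^{-2\rho})$. The mean of $A_j$ is zero on all these circles, since its flux is zero. By interior estimates, $A_j$ and its derivatives are $O(e^{-\rho})$ on the neck for $\rho\geq1$. Beyond the neck the derivatives are $O(|t|)$, and $A_j=O(L|t|)$. The same holds for $B_j$. Hence $\overline\partial\Psi$ and its derivatives are $O(e^{-2\rho})$ on the neck and $O(L|t|^2)$ beyond it.

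Write $z=e^{-\rho+i\theta}$ and $\Psi=\sum\Psi_n(\rho)e^{in\theta}$. For $n\geq1$ we obtain $\Psi_n'+n\Psi_n=O(n^{-2}e^{-2\rho})$. We integrate this from a fixed $\rho_0$ and use (iii); for $n=1$ we then let $\rho_0\to\infty$. On $e^{-1}\leq|w|\leq1$ this gives
\[ \Psi_1e^{i\theta}=(c+o(1))\,t/w\, ,\qquad\Psi_n=O(n^{-2}L|t|^2)\quad(n\geq2)\, . \]
Let $\Omega'$ be the part of $\Omega$ beyond the circle $|w|=e^{-1}$. By Stokes' theorem,
\[ \int_{\Omega'}\big(|\partial\Psi|^2-|\overline\partial\Psi|^2\big)=\pi\sum_{n\in\zz}n|\Psi_n|^2\leq\pi\sum_{n\geq1}n|\Psi_n|^2=O(|t|^2)\, , \]
the coefficients being taken on that circle. So $\Psi/t$ has bounded Dirichlet integral on $\Omega'$, and $\overline\partial(\Psi/t)$ is negligible there.

Pass to a subsequence and subtract a constant on each piece. Then $\Psi/t$ converges on each component to a holomorphic function. These functions have finite Dirichlet integral, so they extend over the nodes other than $e$. On the component $C'$ adjacent to $e$, the estimates for the $\Psi_n$ show that the limit extends to a meromorphic function $\Psi'$ whose only pole has principal part $c/w$. Thus $\Psi'$ is an isomorphism $C'\to\pp^1$. On the other components the limit is constant.

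Along a neck in $\Omega'$ the mean of $\Psi/t$ on circles varies negligibly, its derivative being a Fourier coefficient of $\overline\partial(\Psi/t)$. So if two half-edges at $C'$ lay on a simple cycle of $\Gamma$, then $\Psi'$ would take the same value at two distinct points. Therefore all edges at $C'$ are bridges.

By stability there is such a bridge $e'\neq e$. Let $\alpha_j,\beta_j$ be the means of $A_j,B_j$ on its neck; they are $O(L|t|)$. The functions
\[ \Big(\Psi-\sum_j\alpha_jB_j\Big)\Big/t-\mathrm{const}\, ,\qquad A_j-\alpha_j\, ,\qquad(B_j-\beta_j)/t \]
satisfy (i)--(iii) for $e'$, with limit $\Psi'$. As the derivative of $\Psi'$ does not vanish at $e'$, this contradicts the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
Let $g_u\geq2$ and $\sigma\in\hh(C_u)$. Write $\sigma=\sum\phi_j^0\wedge\psi_j^0$ with real harmonic forms on $C_u$, and put $U^0=U_\sigma/2\pi$, so that $d{*}dU^0=-\sigma$.

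On each end, each of $\phi_j^0,\psi_j^0,dU^0$ is the differential of a function which is $O(e^{-\rho})$. Cutting off these functions near $\rho=L/4$ gives closed forms on $X_s$, supported on the piece $u$, whose classes do not depend on $s>0$. Let $\phi_j,\psi_j$ be the harmonic representatives of the first two. They differ negligibly from the cut-off forms. Let $\beta$ be the cut-off of $dU^0$ and $\vartheta$ its harmonic representative. Then $dU=\beta-\vartheta$ up to a negligible error.

Let $\gamma_e$ be the middle circle of the neck $e$ and put $F_e=\int_{\gamma_e}{*}\vartheta$. This flux is the same through all circles of the neck, and $\|\vartheta\|_2\leq\|\beta\|_2=O(1)$. So $F_e=O(L^{-1/2})$. On the other hand $I(\gamma_e)+F_e$ is negligible and $I(\gamma_e)$ is constant. Hence $I(\gamma_e)=0$, and $F_e$ is negligible. Stokes' theorem on the piece $u$ gives
\[ \|\vartheta\|_2^2=\int\beta\wedge{*}\vartheta=\sum_{p\in C_u}\pm U^0(p)F_{e(p)}\, , \]
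so $\vartheta$ is negligible.

Suppose that $u$ lies on a simple cycle of $\Gamma$, which uses the half-edges $p\neq q$ at $u$. The period of $\beta$, and thus of $\vartheta$, on a corresponding loop is $\pm(U^0(p)-U^0(q))$. Therefore $U_\sigma(p)=U_\sigma(q)$ for all $\sigma$, and $C_u$ is hyperelliptic by Corollary \ref{separate}.

Otherwise there is a bridge $e$ at a point $p\in C_u$. On the corresponding region $\Omega$ we have $\phi_j=dA_j$ and $\psi_j=dB_j$, with $A_j,B_j$ as in Lemma \ref{bridge}(i). The form ${*}dU+\sum A_j\,dB_j$ is closed on $\Omega$, and its periods $I(\gamma)$ are constant in $s$. They can be computed on loops of length $O(L)$ beyond $\gamma_e$, where the form is negligible. So the form is exact, say equal to $dW$. The function $\Psi=U+iW$ then satisfies
\[ d\Psi=2\partial U+i\sum_jA_j\,dB_j\, . \]
Hence $\Psi,iA_j,B_j$ satisfy the hypotheses of Lemma \ref{bridge}, after subtracting a constant from $\Psi$, with $c=2\partial_zU^0(p)$. We conclude that $dU_\sigma(p)=0$ for all $\sigma$, and Corollary \ref{separate} applies again.
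\end{proof}

\section{The height at a singular fibre}

In this section $\xx\to T$ is defined over $K$ and has genus $g\geq2$. We compute the constant term of the height at $t_0$. Let $m$ and $\mu$ be the measures of Section \ref{local} on the dual graph $\Gamma$.

For a vertex $u$ with $g_u\geq1$ put $\xi_u=K_{C_u}/(2g_u-2)$, or let $\xi_u$ be any point if $g_u=1$. Let $f_u$ be the harmonic function on $\Gamma\setminus\{u\}$, with values in $\mathrm{Jac}(C_u)(\qbar)\otimes\rr$, which tends to $p-\xi_u$ along each half-edge $p$ at $u$. Put
\[ M_u=\int_{\Gamma\setminus\{u\}}f_u\,m\, ,\qquad q_u=\sum_{i,j}|(M_u)_{ij}|^2-\frac{|\tr M_u|^2}{g-1}\, . \]
At most $g-g_u\leq g-1$ diagonal entries of $M_u$ are non-zero. So $q_u\geq0$ by the Cauchy--Schwarz inequality. We define
\begin{equation}\label{hinfty}
h^\infty(t_0)=\sum_{g_u\geq2}h(C_u)+6\sum_{g_u\geq1}q_u\, .
\end{equation}
This number is unchanged by a finite base change of $T$.

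After such a base change we can choose the data $x,\xi,\xi'$ of \eqref{Lambda} on the generic fibre, supported on sections, as follows. The divisors $\xi,\xi'$ come from pluricanonical forms which are regular along the fibre at $t_0$ and vanish on none of its components. The supporting sections are disjoint at $t_0$ and avoid the nodes. The cotangent vector along $x$ is regular and non-zero at $t_0$. We write $\Lambda(\Gamma)$ for \eqref{Lambda} evaluated on $\Gamma$.

\begin{theorem}\label{limit}
For each place $v$ there is a constant $c_v$, zero for almost all $v$, such that
\[ \Lambda_v(X_s)=-\Lambda(\Gamma)\log|s|_v+c_v+o(1)\qquad\text{as }|s|_v\to0\, . \]
These constants satisfy $2\sum_vn_vc_v=h^\infty(t_0)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the local expansion.} We form the matrix $m$ of $X_s$ from orthonormal bases on the $C_u$ and from the $\eta_{a_i}$. The latter are orthonormalised by the inverse square root of the Gram matrix \eqref{gram}.

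An entry that mixes two components is negligible. An entry that mixes a component with a cycle is a combination, with coefficients $O(L^{-1/2})$, of tame measures with zero shadow. Its energy is $O(1/L)$. All other measures in \eqref{Lambda} are tame. The shadow of the cycle block is
\[ m+L^{-1}\sum_u\dot m_u+O(L^{-2})\, ,\qquad\dot m_u=N_u\delta_u-\tfrac12(N_um+mN_u)\, . \]
The block of $C_u$ is the sum of $\mu_u\cdot\mathrm{Id}$ and a traceless matrix of measures of mass zero. In Lemma \ref{energy} the traceless part contributes $\frac12\varphi_v(C_u)$, by Lemma \ref{phi}, and its cross terms sum to zero. We obtain the stated expansion, with
\[ c_v=\sum_u\Big(\mathcal L_u(G_{u,v})-\tfrac12\varphi_v(C_u)\Big)\, . \]
Here $G_{u,v}$ is the Green kernel of $C_u$, and $\varphi_v(C_u)=0$ if $g_u\leq1$. The quantity $\mathcal L_u$ is the sum of
\begin{itemize}
\item[(a)] the expression \eqref{Lambda} with each $E(\sigma,\tau)$ replaced by $E_u(D_u(\sigma),D_u(\tau))$, where the block of $u$ in $m$ is taken to be $\mu_u\cdot\mathrm{Id}$, and
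\item[(b)] the derivative of $\Lambda(\Gamma)$ when $m$ varies by $\dot m_u$ and $\mu$ by $\frac1g\tr\dot m_u$.
\end{itemize}
Thus $\mathcal L_u(G_{u,v})$ is a linear combination of finitely many values of $G_{u,v}$, with coefficients independent of $v$. So $c_v=0$ for almost all $v$.

Summing over $v$ replaces $G_{u,v}$ by the pairing \eqref{pairing} on $C_u$, extended by $(\mu_u,\cdot)=0$. If $g_u=0$ the sum is zero, by the product formula. From now on let $g_u\geq1$.

\emph{Step 2: the coefficient of $\varpi_u$.} If $D_u(\sigma)$ contains $\mu_u$ with coefficient $k$, the constant in \eqref{pairing} contributes $-k^2\varpi_u$ to its energy. We have $k=0$ for $x-\xi$ and $k=-g_u/g$ for $x-\mu$. For the $m_{ij}-\delta_{ij}\mu$ we have $\sum k^2=g_u-g_u^2/g$. There is no contribution to $N_u$. The coefficient of $\varpi_u$ is therefore
\[ (2g+1)g_u^2/g+g_u-g_u^2/g=g_u(2g_u+1)\, . \]
By \eqref{zhang}, this term and the terms $-\frac12\varphi_v(C_u)$ add up to $\frac12h(C_u)$ if $g_u\geq2$. They vanish if $g_u=1$.

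\emph{Step 3: an identity on the graph.} It remains to show that the N\'eron--Tate terms add up to $3q_u$. Using an orthonormal basis, we may assume that $p\mapsto p-\xi_u$ is a real-valued function $\pi$. Write $f=f_u$ and $M=M_u$. Let $f_2$ be the harmonic function on $\Gamma\setminus\{u\}$ with boundary values $\pi(p)^2$.

The measures in (a) consist of a measure on $\Gamma\setminus\{u\}$ and a combination of points of $C_u$ and of $\mu_u$. For such a measure $\sigma$ we define $\sigma(f)$ by integration, giving $f$ the value $\pi$ at points of $C_u$ and $0$ at $\mu_u$. We define $\sigma(f^2)$ and $\sigma(f_2)$ in the same way, with $\pi^2$ in place of $\pi$. We claim that
\begin{equation}\label{trace}
\tr M=g\mu(f)=(g-1)\xi(f)=(g-1)\xi'(f)\, .
\end{equation}
The first equality is clear. The part of $(2g-2)\xi$ on $C_u$ has class $K_{C_u}+\sum p$, and the same holds for $\xi'$. So $(2g-2)\xi(f)=\sum_{u'\neq u}K_\Gamma(u')f(u')+\sum_p\pi(p)$.

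The mass of $g\mu$ on an edge $e$ is $1-R_e/\ell_e$, where $R_e$ is the effective resistance between its ends $e^\pm$. So the claim amounts to
\[ \sum_e\big(f(e^+)+f(e^-)\big)R_e/\ell_e=2\sum_{u'\neq u}f(u')\, . \]
Let $j$ be the Green kernel of $\Gamma$ grounded at $u$, and put $d(u')=j(u',u')$. Then $R_e=d(e^+)+d(e^-)-2j(e^+,e^-)$. Moreover $\sum_{e=u'u''}(d(u')-j(u',u''))/\ell_e=1$ for each $u'\neq u$. The difference of the two sides is therefore
\[ -\sum_e\big(f(e^+)-f(e^-)\big)\big(d(e^+)-d(e^-)\big)/\ell_e\, . \]
This vanishes because $f$ is harmonic and $d(u)=0$. We write $\theta$ for the number \eqref{trace}.

\emph{Step 4: the N\'eron--Tate terms.} By Green's identity, the values of $\pi$ and $\pi^2$ on $D_u(\sigma)$ are $\sigma(f)$ and $\sigma(f_2)$. With $k$ as in Step 2, the N\'eron--Tate part of the energy of $D_u(\sigma)$ is then $-\sigma(f)^2-k\,\sigma(f_2)/g_u$. So the contributions of (a) to the three energy terms in \eqref{Lambda} are
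\begin{align*}
E(x-\xi,x-\xi')&:\quad-(f(x)-\xi(f))^2\, ,\\
E(x-\mu)&:\quad-(f(x)-\mu(f))^2+(f_2(x)-\mu(f_2))/g\, ,\\
\textstyle\sum E(m_{ij}-\delta_{ij}\mu)&:\quad-\tr M^2+\theta^2/g+\mu(f_2)\, .
\end{align*}

For (b), observe that $df$ is a cycle on $\Gamma$, say $df=\sum b_ia_i$. We have $b_i=-\pi(\partial_ua_i)$, so the sum over $v$ replaces $N_u$ by $-(b_ib_j)$. Put $\chi=(df)^2dx$ and $\chi_0=\chi-\chi(\Gamma)\delta_u$; then $\tr\dot m_u=\chi_0$. The function $\psi=(f_2-f^2)/2$ is continuous on $\Gamma$, vanishes at $u$, and satisfies $\Delta\psi=\chi_0$. Writing $G$ for the Green kernel of $\Gamma$, we get $G(\cdot,\chi_0)=\psi-\mu(\psi)$.

The derivative of $E(x-\mu)$ is thus $-\frac2g(\psi(x)-\mu(\psi))$. The derivative of the third term is
\[ 2\sum_{i,j}G(m_{ij},(\dot m_u)_{ij})=2\sum_iG(a_i\,df,a_i\,df)-2G(u,\chi)=2\sum_iE(a_i\,df-b_i\delta_u)-2\mu(\psi)\, . \]
The measure $a_i\,df-b_i\delta_u$ is the divergence of the flow $fa_i$. Its energy is the squared norm of $fa_i$ minus that of its projection to the cycles. Summing over $i$ gives $g\mu(f^2)-\tr M^2$, since the vertex blocks contribute equally to both of these terms.

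Adding (a) and (b), the second and third terms become
\[ -(f(x)-\mu(f))^2+\frac{f(x)^2-\mu(f^2)}g\qquad\text{and}\qquad-3\tr M^2+\frac{\theta^2}g+(2g+1)\mu(f^2)\, . \]
We substitute in \eqref{Lambda}. By \eqref{trace} the terms in $f(x)$ cancel, and what remains is
\[ (2g+1)\Big[\mu(f^2)-\frac{\theta^2}{g(g-1)}\Big]+3\tr M^2-\frac{\theta^2}g-(2g+1)\mu(f^2)=3\tr M^2-\frac{3\theta^2}{g-1}\, . \]
This is $3q_u$.
\end{proof}

\begin{example}
For two curves of genera $g_1,g_2\geq2$ joined at points $p_1,p_2$ we find
\[ h^\infty=h(C_1)+h(C_2)+\frac{6g_2(g_1-1)}{g-1}|p_1-\xi_1|^2+\frac{6g_1(g_2-1)}{g-1}|p_2-\xi_2|^2\, . \]
\end{example}

\begin{corollary}\label{constant}
Let $T$ be projective and $\xx\to T$ non-isotrivial. Suppose that $h(X_t)=c$ for all but finitely many $t\in T(\qbar)$. Then the family has a singular fibre, and $c=h^\infty(t_0)$ for every $t_0\in T(\qbar)$.
\end{corollary}

\begin{proof}
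Fix $t_0$ and make the choices preceding Theorem \ref{limit}. Let $B\ni t_0$ be a finite set of points outside which the marked curve is smooth and the cotangent vector is regular and non-zero. For $b\in B$ let $\Lambda_b$ be \eqref{Lambda} at the place $b$ of the function field, so that $\Lambda_{t_0}=\Lambda(\Gamma)$. Choose a function $F=s^{-d}(1+O(s))$ on $T$ whose only pole is $t_0$.

Let $\Sigma$ consist of the archimedean places and those dividing an integer $n\geq2$. For suitable $n$ we have $c_v=0$ outside $\Sigma$, and all these data spread out over the $\Sigma$-integers, with the points of $B$ disjoint and $F$ finite. Let $v\notin\Sigma$, and suppose that $t$ meets $b$ at $v$ with multiplicity $i_v(t,b)$, measured by $-\log|\cdot|_v$. Then the marked graph of $X_t$ is the marked graph at $b$ scaled by $i_v(t,b)$. The order of the cotangent vector scales in the same way. Hence
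\[ \Lambda_v(X_t)=\sum_{b\in B}\Lambda_b\,i_v(t,b)\qquad(v\notin\Sigma)\, . \]

Put $N=(n+1/n)^k$ and let $k\to\infty$, so that $|N|_v\to\infty$ for all $v\in\Sigma$. We sum over the $d$ points with $F(t)=N$. For $v\notin\Sigma$ the sum of the $i_v(t,b)$ is $-\log|N-F(b)|_v$ if $b\neq t_0$, and zero if $b=t_0$. For $v\in\Sigma$ each of the points has $-d\log|s|_v=\log|N|_v+o(1)$. Proposition \ref{localformula}, Theorem \ref{limit} and the product formula now give
\[ dc=\sum_{F(t)=N}h(X_t)=2\Big(\sum_{b\in B}\Lambda_b\Big)\sum_{v\in\Sigma}n_v\log|N|_v+d\,h^\infty(t_0)+o(1)\, . \]
So $\sum_b\Lambda_b=0$ and $c=h^\infty(t_0)$. By Proposition \ref{localformula} the height of the generic fibre over the function field is zero. For a smooth non-isotrivial family it would be positive, by Arakelov's theorem \cite[Corollary 1.3.4]{zh}.
\end{proof}

\section{Comparison with a N\'eron--Tate height}

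In this section we show that the height in a family is determined, up to a constant, by topological data. Let $S$ be a smooth connected quasi-projective complex variety carrying a smooth family of curves $X_t$. Let $\vv$ be the variation of Hodge structure $H^3(X_t^3,\qq(2))$, with the cup product $\vv\otimes\vv\to\qq(1)$. Let $\cl\in H^1(S,\vv)$ be the class of the normal function.

Consider a polarised abelian scheme $A$ over $S$, possibly zero, with a section $P$. Put $\vv'=H_1(A_t,\qq)$ and let $\cl'\in H^1(S,\vv')$ be the class of $P$. We call $(A,P)$ an \emph{abelian model} of the family if:
\begin{itemize}
\item[(i)] there is an injection of local systems $\iota:\vv'\to\vv$ with $\iota(\cl')=\cl$, under which the cup product becomes a non-zero multiple of the polarisation;
\item[(ii)] $\cl'$ does not come from a proper local subsystem of $\vv'$;
\item[(iii)] $H^0(S,\vv')=0$.
\end{itemize}

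\begin{proposition}\label{compare}
Suppose that the family and an abelian model $(A,P)$ of it are defined over $\qbar$. Then there are constants $c_0$ and $c_1\geq0$ such that
\[ h(X_t)=c_1\hat h(P_t)+c_0\qquad\text{for all }t\in S(\qbar)\, , \]
where $\hat h$ is the N\'eron--Tate height of the polarisation.
\end{proposition}

We first recall the cohomological description of local heights; see \cite{be}, \cite[Section 3]{hain} and \cite{sch}. Let $Z,W$ be homologically trivial cycles with disjoint supports on a smooth projective variety $Y$, of codimensions $p$ and $\dim Y+1-p$. They define a \emph{mixed extension}. This is an object with graded pieces $\qq$, $V=H^{2p-1}(Y)(p)$ and $\qq(1)$, whose two partial extensions are the Abel--Jacobi classes of $Z$ and $W$. Two mixed extensions with the same partial extensions differ by an element of $\mathrm{Ext}^1(\qq,\qq(1))$.

For relative cycles in a smooth projective family $f$, the class of $Z$ and the trace map of $W$ form a complex $\qq\to Rf_*\qq(p)[2p]\to\qq(1)[2]$, since the supports are disjoint. This gives a mixed extension of lisse $\ell$-adic sheaves, or of admissible variations, compatible with restriction to fibres.

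At an archimedean place, $V$ splits off from the real mixed Hodge structure because it has weight $-1$. What remains is an element of $\mathrm{Ext}^1(\rr,\rr(1))=\rr$, and this is the local height.

At a finite place $v\nmid\ell$, let $Y$ be a product of curves or an abelian variety. By Grothendieck's description of the monodromy on $H^1$, the inertia invariants of $V$ and of $V^\vee(1)$ have negative weights. So neither has Galois invariants. Local duality and the Euler characteristic formula then give $H^1(K_v,V)=0$. Again $V$ splits off, and we take the valuation of the remaining class in $H^1(K_v,\qq_\ell(1))$.

For divisors and zero-cycles this valuation is N\'eron's symbol. In general it is the intersection number on a regular model, provided that $Z$ is extended by a cycle which is cohomologically trivial on the special fibre. The extension of $\Delta_\xi$ in \cite{gs} has this property. Indeed, it is numerically trivial on each component of the special fibre. These components are smooth threefolds birational to products of curves over a finite field. They satisfy Tate's conjecture for divisors, so their numerically trivial $1$-cycles are homologically trivial \cite[Sections 2 and 5]{ta}. By weights, the class then vanishes on the whole special fibre.

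\begin{proof}[Proof of Proposition \ref{compare}]
Let everything be defined over $K$. Consider the map
\[ \mathrm{Hom}(\vv',\vv)\to H^1(S,\vv)\, ,\qquad\kappa\mapsto\kappa(\cl')\, . \]
It is injective, by (ii) and the semisimplicity of the monodromy. Its $\ell$-adic version is Galois equivariant, and $\cl$ is Galois invariant. So $\iota$ is a morphism of $\ell$-adic sheaves over $K$, for every $\ell$.

At any complex embedding of $K$, the equation $\kappa(\cl')=\cl$ has a unique solution over $\qq_\ell$, which is therefore rational. The map above is a morphism of mixed Hodge structures, and $\cl$ is a Hodge class. So this solution is a morphism of variations. Thus in all realisations we have compatible orthogonal decompositions $\vv=\vv'\oplus\vv''$.

Each point of $S(\qbar)$ has a Zariski neighbourhood $S^0$ over which, by the moving lemma, $\Delta_\xi$ is rationally equivalent to a relative cycle disjoint from it. After shrinking $S^0$ there is also a relative divisor on $A$, disjoint from $(P)-(0)$, which represents the image of $P$ in the dual abelian scheme. It suffices to prove the formula on each $S^0$, with $c_1$ the multiple in (i) up to a universal factor. Let $\mathcal M$ and $\mathcal M'$ be the two mixed extensions on $S^0$, the second scaled by this multiple.

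Consider first the underlying local systems. The $\vv''$-components of both partial extensions of $\mathcal M$ vanish. So $\mathcal M=\vv''\oplus\mathcal M_1$, and the isomorphism class of $\mathcal M_1$ does not depend on the splitting. The partial extensions of $\mathcal M_1$ are isomorphic to those of $\mathcal M'$, uniquely by (iii). The difference of $\mathcal M_1$ and $\mathcal M'$ is a well-defined class $\mathfrak k\in H^1(S^0,\qq(1))$.

The same construction works with real admissible variations at an archimedean place $v$, and with $\ell$-adic sheaves on $S^0_{K_v}$ at a finite place $v\nmid\ell$. Indeed, a geometrically trivial extension of the unit object by $\vv$ comes from a constant extension by the geometric invariants of $\vv$. These invariants form a direct summand of every fibre. So the constant extension is trivial, by the facts recalled above. We obtain for each $v$ an extension $\mathfrak k_v$ of the unit object by its Tate twist, with geometric class $\mathfrak k$. Its value at $t$ gives the difference of the two local heights at $t$.

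The existence of $\mathfrak k_v$ at our given complex place shows that $\mathfrak k$ is a Hodge class. It is therefore represented by a logarithmic $1$-form with periods in $\qq(1)$. This form is $d\log\upsilon$ for some $\upsilon\in\mathcal O(S^0)^*\otimes\qq$, which we may take to be defined over $K$. For each $v$, the difference of $\mathfrak k_v$ and the Kummer class of $\upsilon$ is geometrically trivial, hence constant.

So the difference of the two local heights at $t$ is $\pm\log|\upsilon(t)|_v$, with a sign independent of $v$, plus a constant depending on $v$. Evaluation at one point shows that almost all of these constants vanish. The product formula gives $h(X_t)=c_1\hat h(P_t)+c_0$.

It remains to determine the sign of $c_1$ when $A\neq0$. Applying $dd^c$ to the archimedean identity shows that the curvature form of the Gross--Schoen height is $c_1$ times that of $\hat h(P)$. Both forms are semi-positive, by a theorem of Hain (cf.\ \cite[Section 2]{gz}). The second is non-zero, since otherwise $P$ would be locally constant and $\cl'=0$. Hence $c_1\geq0$.
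\end{proof}

\section{Non-negativity of the height}

In this section we derive our main result. Let $g\geq3$. We say that a complex curve of genus $g$ lies in the \emph{Betti stratum} if its moduli point lies on an irreducible germ of an analytic curve along which the normal function is locally constant. We denote by $\hfal$ the stable Faltings height.

\begin{theorem}\label{main}
Let $g\geq3$.
\begin{itemize}
\item[(a)] Every curve $X$ over $\qbar$ of genus $g$ in the Betti stratum satisfies $h(X)\geq0$.
\item[(b)] There is a constant $B(g)$ such that $h(X)\geq0$ for every curve $X$ over $\qbar$ of genus $g$ with $\hfal(X)\geq B(g)$.
\end{itemize}
\end{theorem}

We need the Ax--Schanuel theorem for admissible variations of mixed Hodge structure, proved independently by Chiu and by Gao and Klingler \cite[Theorem 1.1]{gk}. Consider such a variation on a smooth variety $S$, with connected algebraic monodromy group $\mathbf N$. Let $\mathcal D$ be the orbit of a period point under $\mathbf N(\rr)^+\mathcal R_u(\mathbf N)(\cc)$. Let $\mathcal Z$ be an irreducible analytic subset of the graph of the period map, with Zariski dense image in $S$. The theorem states that
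\begin{equation}\label{as}
\dim\mathcal Z^{\mathrm{Zar}}-\dim\mathcal Z\geq\dim\mathcal D\, ,
\end{equation}
the closure being taken in the product of $S$ with the compact dual. Its use in the next lemma follows the treatment of Betti maps in \cite{acz}, \cite{gao} and \cite{gz}.

\begin{lemma}\label{model}
Let $X$ be a curve over $\qbar$ in the Betti stratum. Then $X$ is the fibre at a $\qbar$-point of a family over a variety $S$ which has an abelian model $(A,P)$. Moreover there is a curve $T\subset S$ over which $P$ is torsion and the family is non-isotrivial. All these data can be chosen over $\qbar$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a germ as in the definition, in a moduli space with level structure. Let $S$ be a resolution of its Zariski closure over $\cc$, and lift $\mathcal C$ to $S$. The normal function is an admissible extension of $\qq$ by $\vv$.

The unipotent radical of its monodromy group is the smallest local subsystem $\uu\subset\vv$ from which $\cl$ comes. It is a subvariation \cite{andre}, and it lies in the primitive cohomology because $\Delta_\xi$ is primitive. Let $2r$ be its rank. By the theorem of the fixed part, the normal function is locally constant modulo $\uu$. So a local lift $\beta$ of it to $\vv_\rr$ takes values in $\beta_0+\uu_\rr$, where $\beta_0$ is the value on $\mathcal C$. The fibres of $\beta$ are the zero sets of holomorphic sections of the rank $r$ bundle $(\uu\otimes\mathcal O)/F^0$. These sections depend continuously on the value of $\beta$.

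Let $\mathcal D_0$ be the monodromy orbit for $\vv$, so that $\dim\mathcal D=\dim\mathcal D_0+r$. The condition $\beta=\beta_0$ says that a fixed real vector lies in $F^0$. It cuts out an algebraic subset of $\mathcal D$ isomorphic to $\mathcal D_0$. Let $\mathcal Z$ be a component, containing $\mathcal C$, of the corresponding part of the graph. Then $\dim\mathcal Z^{\mathrm{Zar}}\leq\dim S+\dim\mathcal D_0$, and \eqref{as} gives
\[ 1\leq\dim\mathcal Z\leq\dim S-r\, . \]
So a fibre of $\beta$ has a component of codimension exactly $r$. On a transversal $r$-dimensional disc the corresponding section has an isolated zero, which persists under small perturbations. Thus the image of $\beta$ has interior points in $\beta_0+\uu_\rr$. By Sard's theorem and real analyticity, $\beta$ is a submersion on a dense open set.

By Griffiths transversality, the derivative of $\beta$ takes values in $F^{-1}/F^0$. Hence $\uu$ has type $\{(-1,0),(0,-1)\}$, and it is the homology of an abelian scheme $A$ of relative dimension $r$, polarised by a multiple of the cup product. A multiple of the $\uu$-component of the normal function is a section $P$ of $A$. It is algebraic, being admissible \cite{sa}.

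Conditions (i) and (ii) hold by construction. If $\uu$ had non-zero invariants, then $P$ would project to a morphism from $S$ to a constant factor of $A$, up to isogeny. This morphism is constant on $\mathcal C$, hence on $S$, which contradicts (ii). So $(A,P)$ is an abelian model.

Since $\beta$ is a submersion on a dense open set, $P$ is torsion at some point where the map from $S$ to the moduli space is an immersion. If $n$ is its order there, the locus $nP=0$ has dimension at least $\dim S-r\geq1$ at that point. We take for $T$ a curve in this locus through the point.

These data, together with the identification of one fibre with $X$, spread out over an irreducible $\qbar$-variety. After shrinking it, the resulting family of varieties $S$ is smooth and topologically locally trivial \cite{ve}, and the family of curves over each $T$ remains non-isotrivial. The local systems, their pairings and the classes $\cl,\cl'$ are defined on the total space. As (i)--(iii) are topological conditions, they hold on every fibre. We specialise at a $\qbar$-point.
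\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ lie in the Betti stratum and take $S,A,P,T$ as in Lemma \ref{model}. By Proposition \ref{compare} we have $h(X)\geq c_0$, and $h(X_t)=c_0$ for all $t\in T(\qbar)$.

After a finite base change, the family over $T$ extends to a stable curve over a smooth projective curve. By Corollary \ref{constant} it has a singular fibre, say at $t_0$, and $c_0=h^\infty(t_0)$. The class $\cl=\iota(\cl')$ vanishes on $T$. So the normal function is locally constant on $T$, by the theorem of the fixed part.

By Theorem \ref{boundary}, every component $C_u$ of genus at least two is hyperelliptic. For such a component $\Delta_\xi$ is torsion \cite{gs}, so $h(C_u)=0$. Now \eqref{hinfty} gives
\[ h(X)\geq c_0=6\sum_uq_u\geq0\, . \]
This proves (a).

By Gao and Zhang \cite[Theorem 1.1 and Remark 1.3]{gz}, there are $\epsilon,c>0$, depending only on $g$, such that $h(X)\geq\epsilon\hfal(X)-c$ for every curve $X$ over $\qbar$ outside the Betti stratum. So (b) holds with $B(g)=c/\epsilon$.
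\end{proof}

\begin{corollary}\label{finite}
Fix $g\geq2$ and $d\geq1$. Up to isomorphism over $\qbar$, all but finitely many curves of genus $g$ over number fields of degree at most $d$ satisfy \eqref{conj}. For these curves the modified diagonal has non-negative height for every base divisor of degree one.
\end{corollary}

\begin{proof}
For $g=2$ we have $h=0$. For $g\geq3$ the first statement follows from Theorem \ref{main}, the Northcott property of the Faltings height and Torelli's theorem. Replacing $\xi$ by another base divisor $e$ increases the height by $6(g-1)|e-\xi|^2$ \cite[Theorem 1.3.1]{zh}.
\end{proof}

\begin{remark}
The constant in \eqref{conj} cannot be increased, since hyperelliptic curves give equality. Our proof gives no explicit value of $B(g)$, as the constants of \cite{gz} are not explicit. We do not prove \eqref{conj} for curves of height less than $B(g)$ outside the Betti stratum. Nor do we treat the second half of Zhang's conjecture, that $h(X)=0$ only if $\Delta_\xi$ is torsion.
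\end{remark}

\end{document}
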